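\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Set-up}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{introremark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IW}{\mathbb{W}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
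\newcommand{\sB}{\mathcal{B}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\spe}{\mathrm{sp}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}

\title{\large\textbf{On the Tate conjecture for varieties of K3 type:\\ bad reduction and higher codimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a family of smooth projective varieties over a $p$-adic field, and a summand of its second cohomology which is of K3 type and has non-constant periods. We prove that in every fiber the Tate classes of this summand come from line bundles on the special fiber of a model. There is no assumption on $p$ or on the reduction. It follows that the Tate conjecture holds for all components of all degenerations over finite fields of surfaces with $p_g=1$ and moving periods. For surfaces of general type with $K^2\le 3\chi$ no assumption on periods is needed. We also prove the Tate conjecture in higher codimension for reductions of varieties such as rationally connected fourfolds with $h^{3,1}=1$ and moving periods.
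\end{abstract}

\tableofcontents

\section{Introduction}

Following Hamacher, Yang and Zhao, call a smooth projective family with connected fibers over a smooth connected base of characteristic $0$ a \textbf{$\heartsuit$-family} if $h^{2,0}=1$ and the period map of $H^2$ is non-constant. Their main theorem \cite[Thm.~B]{HYZ} gives the Tate conjecture for divisors on the smooth reductions of such a family modulo $p\gg0$. In this paper we extend it to arbitrary singular reductions, to summands of cohomology groups with larger $h^{2,0}$, and to cycles of higher codimension, in every characteristic. The statement is simplest for surfaces, so we start with them.

\begin{theoremA}
Let $p$ be any prime and $K$ a finite extension of $\Q_p$ with residue field $k$. Let $\sX$ be a flat projective $\sO_K$-scheme whose geometric generic fiber is integral and birational to a smooth projective surface $X$. Assume that
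\begin{enumerate}[\upshape(a)]
\item $X$ is a member of a $\heartsuit$-family, or
\item $X$ is minimal of general type, with $p_g=1$ and $K_X^2\le 3\chi(\sO_X)$.
\end{enumerate}
Then the Tate conjecture holds for every smooth projective surface over a finite field which becomes birational over $\bar k$ to an irreducible component of $\sX_{\bar k}$.
\end{theoremA}

The special fiber may be reducible, non-reduced and arbitrarily singular, and its components are not assumed to lift. The closest earlier result is due to Guo and Yang \cite{GY}. They allow rational double points when $p\ge5$, under conditions on the discriminant and on the Kodaira--Spencer map. Case (b) carries no hypothesis on moduli. It covers $K_X^2\le6$ if $q=0$ and $K_X^2\le 3$ if $q=1$, and uses no classification. The surfaces of general type in \cite[Thm.~C]{HYZ} and \cite[Thm.~1.2]{GY} have $K_X^2=1$.

We turn to the general theorem. A polarizable variation of Hodge structures (VHS) of weight $0$ is \emph{of K3 type} if its Hodge types are among $(1,-1)$, $(0,0)$, $(-1,1)$ and $h^{1,-1}=1$. We call a polarizable VHS a \textbf{$\heartsuit$-variation} if each irreducible summand is either of type $(0,0)$, or of K3 type with non-constant period map.

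Let $K$ be a complete discretely valued field of characteristic $0$ whose residue field $k$ is finitely generated over $\IF_p$. Fix an isomorphism $\bar K\cong\IC$ and a prime $\ell\ne p$. A \emph{model} of a projective $K$-variety $X$ is a flat projective $\sO_K$-scheme $\sX$ with generic fiber $X$. It comes with a specialization map $\spe\colon H^*(\sX_{\bar k},\Q_\ell)\to H^*(X_{\bar K},\Q_\ell)$. A \emph{Tate class} is a class fixed by an open subgroup of the Galois group.

\begin{theoremB}
Let $f\colon X\to S$ be a smooth projective morphism with geometrically connected fibers, where $S$ is a smooth geometrically connected $K$-variety. Let $V\subseteq R^2f_{\IC*}\Q(1)$ be a sub-VHS which is a $\heartsuit$-variation, and let $x\in S(K)$. If $k$ is infinite, assume that an open subgroup of the inertia group acts trivially on $V_x\otimes\Q_\ell$.

Then, after a finite extension of $K$, there is a model $\sX$ of $X_x$ such that every Tate class in $V_x\otimes\Q_\ell$ lies in the image of
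\[
\spe\circ c_1\colon \Pic(\sX_k)\otimes\Q_\ell\longrightarrow H^2(X_{x,\bar K},\Q_\ell(1)).
\]
\end{theoremB}

Nothing is assumed about the complement of $V$, and $X_x$ need not have good reduction. This lets us apply the theorem to auxiliary subvarieties, whose Hodge numbers and reduction we cannot control, and so reach higher codimension.

\begin{theoremC}
Let $\sfM$ be an integral scheme, flat and of finite type over $\Z$. Let $f\colon\sX\to\sfM$ be smooth and projective with geometrically connected fibers, and let $i\ge1$. Assume that
\begin{enumerate}[\upshape(i)]
\item $R^{2i}f_{\IC*}\Q(i)$ is a $\heartsuit$-variation on each component of the smooth locus of $\sfM_\IC$, and
\item $H^{2i}$ of the geometric generic fiber is supported in codimension $i-1$.
\end{enumerate}
Then every fiber of $f$ of positive characteristic satisfies the Tate conjecture in codimension $i$.
\end{theoremC}

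For $i=1$ condition (ii) is empty, so Theorem C contains \cite[Thm.~B]{HYZ}, with no restriction on $p$. In general the generalized Hodge conjecture predicts that (i) implies (ii). For rationally connected fourfolds and $i=2$, condition (ii) holds by \cite{BS}. Their $H^2$ and $H^6$ are algebraic, so if $h^{3,1}=1$ and the periods move, their smooth reductions satisfy the Tate conjecture in all codimensions. This applies in every characteristic to smooth cubic fourfolds, and to smooth sections of $\mathrm{Gr}(2,5)$ by a hyperplane and a quadric (see \cite{DIM} for their period map). The former were treated by Charles \cite{Cha13} for $p\ge5$ and by Madapusi Pera \cite{MP15} for $p\ge3$, and the latter by Fu and Moonen \cite{FM} for $p\ge5$.

\paragraph{Sketch of Proofs}
As in \cite{MP15,HYZ}, we compare $X$ with a Kuga--Satake abelian variety. We make the comparison on $p$-adic analytic generic fibers, so no integral period morphism is needed.

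\medskip\noindent\textbf{(1)} Lifting the transition functions of a line bundle on the special fiber of a model gives a cocycle up to a small error. The logarithm of the error is the obstruction class of Berthelot and Ogus \cite{BO}. Equivalently, one obtains a line bundle on $X^\an$ twisted by an analytic gerbe which is trivial modulo $p$. We show that such twisted line bundles form bounded families. This adapts Li's use of Langton's method on rigid Picard functors \cite{Li}. It follows that if a flat de Rham class comes from a special fiber at one point of a connected analytic base, then it does so at every point (Corollary~\ref{cor:continuation}). This is an analogue, for arbitrary reduction, of the variational theorems of Morrow \cite{Mor} and Lazda--P\'al \cite{LP}.

\medskip\noindent\textbf{(2)} On the Kuga--Satake side we produce enough classes by Tate's finiteness argument \cite{Tat}. We use it in the form of a growing discriminant, as in \cite{LMS,Cha16}. For good reduction the result is a version of \cite[Thm.~6.4]{MP15}. Analytic continuation makes the argument work for degenerating abelian varieties too.

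\medskip\noindent\textbf{(3)} To move a class from the Kuga--Satake side to $X$, we continue it analytically over a curve. Its obstruction is a section of a line bundle. A minimum principle shows that the continuation reaches either a zero of the obstruction or a small disc around a Noether--Lefschetz point. In both cases the Lefschetz $(1,1)$-theorem gives a class on $X$, which we continue back to the starting point. The density of Noether--Lefschetz points also matches the two Galois actions. It was used for related purposes by Moonen \cite{Moo} and in \cite{GY}.

\medskip\noindent\textbf{(4)} For Theorem A(b) we bound the fibers of the period map by the genus of the canonical curve, and compare this with the expected number of moduli.

\begin{introremark}
One would like to drop the assumption on periods whenever $h^{2,0}=1$. We achieve this only in the range of Theorem A(b). Outside it, Remark~\ref{rmk:constant} reduces the question to one member of each family with constant periods, but our method says nothing about rigid surfaces.
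\end{introremark}

\paragraph{Organization of Paper}
Section 2 introduces twisted line bundles, and Section 3 proves the continuation theorem. Section 4 treats the Kuga--Satake side. Theorems B, A and C are proved in Sections 5, 6 and 7 respectively.

\paragraph{Notations and conventions}
\begin{enumerate}[(a)]
\item $K,k,p,\ell$ are as in Theorem B. To \emph{enlarge} $K$ is to replace it by a finite extension.
\item Analytic spaces are good, Hausdorff, strictly analytic Berkovich spaces, so their rigid points are dense. \emph{Quasi-smooth} means smooth in the sense of rigid geometry, and \emph{smooth} means in addition without boundary. \'Etale maps are those of \cite{Ber}; they are open. \'Etale cohomology is computed on the associated adic spaces.
\item Cochains are alternating \v Cech cochains for finite affinoid covers, and $\delta$ is the \v Cech differential. We write $\|\cdot\|$ for the supremum norm and put $r=|p|^{1/(p-1)}$.
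\end{enumerate}

\section{Preliminaries}

In Sections 2 and 3, $f\colon X\to S$ is a smooth projective morphism to a smooth $K$-variety, with geometrically connected fibers of dimension $d$. Let $\sH=R^2f_*\Omega^\bullet_{X/S}$ with its Gauss--Manin connection, and let $o\colon\sH\to R^2f_*\sO_X$ be the natural map. The sheaves $\sH$ and $R^if_*\sO_X$ are locally free and commute with base change. By GAGA and Tate's acyclicity theorem, their pullbacks to an affinoid are computed by \v Cech complexes.

\subsection{Approximate line bundles}

\begin{definition}
Let $T\to S^\an$ be an affinoid space over $K$ or over a complete extension of $K$. An \emph{approximate line bundle} on $X_T^\an$ is a $1$-cochain $g$ of units with $\|\delta g-1\|<r$.
\end{definition}

With a suitable sign in the total differential, $(\log\delta g,\ d\log g,\ 0)$ is a \v Cech--de Rham cocycle. We call its class $c(g)\in\sH(T)$. Thus $o(c(g))=[\log\delta g]$.

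The cochain $g$ also defines a torsor under $\sO^\times/(1+\sO^{\circ\circ})$, a sheaf used in a similar way in \cite{Heu}. Since $1+\sO^{\circ\circ}$ is uniquely $\ell$-divisible, this sheaf has a Kummer sequence with kernel $\mu_{\ell^n}$. We obtain a section $c_\ell(g)$ of $R^2f_*\Q_\ell(1)$ over $T$.

Both classes are additive in $g$ and compatible with pullback. They do not change if we refine the cover, multiply $g$ by a coboundary, or multiply $g$ by $\exp\epsilon$ with $\|\epsilon\|<r$. If $\delta g=1$, they are the first Chern classes of a line bundle.

\begin{lemma}\label{lem:flat}
Let $T$ be quasi-smooth over $K$. Then $c(g)$ is flat. If $T$ is connected, a flat section of a vector bundle with connection on $T$ which vanishes at one point is zero.
\end{lemma}
\begin{proof}
The cocycle defining $c(g)$ is also a cocycle in the de Rham complex of $X_T^\an$ over $K$, so its class is flat. The zero locus of a section is Zariski closed. If it is non-empty it contains a rigid point, and there the Taylor series of a flat section vanishes.
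\end{proof}

For $x\in S(\bar K)$, let $N(X_x)\subseteq H^2_\dR(X_x/\bar K)$ be the $\Q$-vector space of all classes $c(g)/m$, where $m\ge1$ and $g$ is an approximate line bundle on $X_x$ over a finite extension of $K$. It is functorial in the variety $X_x$ and contains the divisor classes.

\subsection{Twisted line bundles}

\begin{setup}\label{setup:twist}
Suppose that $S$ is affine, $X\subseteq\IP^n_S$, and $R^2f_*\sO_X$ is free. Fix an affinoid domain $\Sigma\subseteq S^\an$ with algebra $R$. Let $\fX$ be the $p$-adic completion of the closure of $X_R$ in $\IP^n_{R^\circ}$, with its standard affine cover $(\fX_i)$. Let $X_i\subseteq X^\an$ be the locus where the $i$th coordinate has maximal absolute value.

Choose algebraic cocycles $e_1,\dots,e_b$ for the standard affine cover of $X$ which give a basis of $R^2f_*\sO_X$. Scale them so that they lie in $p^2\sO_\fX$. We use this basis to view $o$ as a $b$-tuple of functions. For an affinoid $T\to S^\an$ and $a\in\sO(T)^b$ with $\|a\cdot e\|<r$, put
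\[
\beta(a)=\exp(a\cdot e),\qquad a\cdot e=\textstyle\sum_\nu a_\nu e_\nu .
\]
An \emph{$a$-twisted sheaf} consists of sheaves on the $X_{i,T}$ and gluing isomorphisms whose triple composites are $\beta(a)$. Choosing local generators identifies $a$-twisted line bundles with approximate line bundles satisfying $\delta g=\beta(a)$, up to refinement and coboundaries.

We call $(T,a)$ \emph{integral} if $T$ maps to $\Sigma$ and $\|a\|\le1$. In that case $\beta(a)$ is a cocycle of units on $\fX\times_{R^\circ}\mathfrak T$ for a suitable formal model $\mathfrak T$ of $T$, and $\beta(a)\equiv1 \bmod p$. So twisted sheaves on this formal scheme are ordinary sheaves modulo $p$.
\end{setup}

\begin{lemma}\label{lem:standard}
Let $x$ be a rigid point of $\Sigma$ and $c\in N(X_x)$.
\begin{enumerate}[\upshape(a)]
\item For all sufficiently divisible $m$, the class $mc$ is that of a twisted line bundle with integral twist, over a finite extension of $K$.
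\item If $o(c)=0$, then $c$ is the class of a $\Q$-divisor.
\item The rule $c(g)\mapsto c_\ell(g)$ defines a $\Q$-linear map $N(X_x)\to H^2(X_{x,\bar K},\Q_\ell(1))$, written $c\mapsto c_\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $c=c(g)$, on a cover refining the standard one. Write $\log\delta g=a\cdot e+\delta\epsilon$. If $|m|$ is small, then $g^m\exp(-m\epsilon)$ has coboundary $\beta(ma)$ and the same two classes as $g^m$. This proves (a). If $a=0$ we get a line bundle, which is algebraic by GAGA. This proves (b). If $c=0$ this line bundle is numerically trivial, so $c_\ell(g)=0$. This proves (c).
\end{proof}

We write $N_\ell(X_x)$ for the $\Q_\ell$-span of the classes $c_\ell$.

Let $(T,a)$ be integral. A \emph{lattice} of an $a$-twisted line bundle $\sL$ is a coherent twisted sheaf on $\fX\times\mathfrak T$ without $p$-torsion whose generic fiber is $\sL$. Lattices exist: one builds them on $\fX_0,\fX_1,\dots$ in turn, using at each step that a formal model of an ordinary coherent sheaf extends from an open formal subscheme \cite[I, \S5]{BL}. The untwisted form of the next lemma is in \cite[\S4]{Li}.

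\begin{lemma}\label{lem:hilbert}
If $T$ is the spectrum of a complete field, the Hilbert polynomial of the special fiber of a lattice depends only on $\sL$. For general integral $(T,a)$, the polynomial of $\sL_t$ is locally constant in $t\in T$.
\end{lemma}
\begin{proof}
Let $F$ be the field and $\sF,\sF'$ two lattices. By scaling and interpolating with the lattices $\sF+p^j\sF'$, we may assume $p\sF'\subseteq\sF\subseteq\sF'$. Then $\sF'/\sF$ is an ordinary finitely presented sheaf on $\IP^n_{\sO_F}$ killed by $p$. The difference of the two polynomials is the Hilbert polynomial of its derived special fiber. Write $\sF'/\sF=\mathcal E/\mathcal E'$ with $\mathcal E$ a vector bundle on $\IP^n_{\sO_F}$. Both $\mathcal E$ and $\mathcal E'$ are finitely presented and flat over $\sO_F$, and they have the same generic fiber. So the difference is zero.

For general $T$, a lattice becomes flat over $\mathfrak T$ after an admissible blow-up of $\mathfrak T$ and division by torsion \cite[II, Thm.~4.1]{BL}. This is checked on each $\fX_i$, where there is no twist. Hilbert polynomials are locally constant in flat families, and the special fiber of $\mathfrak T$ is connected if $T$ is.
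\end{proof}

We call this polynomial the \emph{Hilbert polynomial} of $\sL$.

\subsection{Line bundles on special fibers}

In this subsection $S=\Spec K$.

\begin{lemma}\label{lem:model}
Given finitely many $c\in N(X)$, after enlarging $K$ there is a model $\sX$ of $X$ such that each $c_\ell$ lies in $\spe\,c_1(\Pic(\sX_k)\otimes\Q)$. Given a morphism from $X$ to the generic fiber of a projective $\sO_K$-scheme, we may arrange that it extends to $\sX$.
\end{lemma}
\begin{proof}
Represent $mc$ by a twisted line bundle with a lattice $\sF$. The first Fitting ideal of $\sF$ is an ordinary open coherent ideal, hence algebraic. Its blow-up is a model on which the pullback of $\sF$ modulo torsion is invertible. The transition functions of this sheaf are units, and they reduce to the cocycle of a line bundle $L$ on the special fiber. Comparing the Kummer sequences gives $mc_\ell=\spe\,c_1(L)$. To treat several classes and the given morphism, take the closure of $X$ in a product.
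\end{proof}

The trace map of a flat morphism commutes with base change \cite[XVIII, 2.9]{SGA4}. So for any model $\sX$ and any class $b$ of top degree,
\begin{equation}\label{eq:trace}
\int_{[X_{\bar K}]}\spe(b)=\int_{[\sX_{\bar k}]}b,
\end{equation}
where components are counted with their multiplicities. This holds for singular $X$ as well.

\begin{lemma}\label{lem:hodgeindex}
Let $d\ge2$ and let $h$ be an ample class on $X$. On the $\Q$-vector space of classes $c_\ell$ with $c\in N(X)$ and $c_\ell h^{d-1}=0$, the pairing $c_\ell c'_\ell h^{d-2}$ is $\Q$-valued and negative definite.
\end{lemma}
\begin{proof}
By weak Lefschetz we may assume $d=2$. Apply Lemma~\ref{lem:model} to finitely many given classes. By \cite[Thm.~6.5]{dJ96}, after enlarging $K$, the resulting model has a projective strictly semistable alteration $\sY$ with geometrically connected fibers. We may assume that the components $Y_i$ of $\sY_k$ are geometrically irreducible. The space $E=\spe\,c_1(\Pic(\sY_k)\otimes\Q)$ contains the pullbacks of $h$ and of the given classes. By \eqref{eq:trace} its intersection form is rational.

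Let $H$ be ample on $\sY$, and take $L\in\Pic(\sY_k)\otimes\Q$ with $\sum_i L\cdot H\cdot Y_i=0$. Up to sign, $(Y_i\cdot Y_j\cdot H)$ is the Laplacian of a connected weighted graph. So we can add to $L$ a combination of the $\sO(Y_j)$ to get $L\cdot H\cdot Y_i=0$ for all $i$. This does not change $\spe\,c_1(L)$. By the Hodge index theorem on the $Y_i$,
\[
(\spe\,c_1(L))^2=\textstyle\sum_i (L|_{Y_i})^2\le0 .
\]
In case of equality $L$ is numerically trivial on $\sY_k$. Then a multiple of $L$ is algebraically trivial, and $c_1(L)=0$. Hence $E$ is negative definite on $H^\perp$. It is therefore negative definite on the orthogonal complement of any class of positive square, such as the pullback of $h$.
\end{proof}

\section{Analytic continuation}

We work in Set-up~\ref{setup:twist} and fix a polynomial $P$.

\subsection{Boundedness}

Slopes and semistability of pure sheaves on $\IP^n$ are defined by the two leading coefficients of the Hilbert polynomial.

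\begin{lemma}\label{lem:langton}
Over a finite extension $K'$ of $K$, a twisted line bundle $\sL$ with integral twist has a lattice whose special fiber is pure and slope semistable.
\end{lemma}
\begin{proof}
We follow Langton's argument as presented in \cite[Thm.~2.B.1]{HL}. Work on the normalization of the flat model of the fiber given by $\fX$; at the end, push forward along the finite map to $\fX_{\sO_{K'}}$. Let $\varpi$ be a uniformizer and $\sF_0$ a reflexive lattice. Then $\sF_0/\varpi$ is pure of dimension $d$.

If $\sF_j/\varpi$ is not semistable, let $\sB_j$ be its maximal destabilizing subsheaf and $\sG_j$ the quotient. Put $\sF_{j+1}=\ker(\sF_j\to\sG_j)$. There is an exact sequence
\[
0\to\sG_j\xrightarrow{\ \varpi\ }\sF_{j+1}/\varpi\to\sB_j\to0,
\]
so purity is preserved. Suppose that the process does not stop. We have $\mu(\sB_{j+1})\le\mu(\sB_j)$, with strict inequality if $\sB_{j+1}\cap\sG_j\neq0$. These slopes are bounded below and have bounded denominators. So for large $j$ the maps $\sB_{j+1}\to\sB_j$ and $\sG_j\to\sG_{j+1}$ are injective, and are isomorphisms outside dimension $\le d-2$. The $\sG_j$ then form an increasing chain inside their common reflexive hull, so they stabilize.

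After reindexing, $\varpi^j$ induces an isomorphism $\sF_0/\sF_1\to\sF_j/\sF_{j+1}$ for all $j$. Thus $\sG=\varprojlim\sF_0/\sF_j$ is a coherent twisted quotient of $\sF_0$, flat over $\sO_{K'}$, with special fiber $\sG_0$. Its kernel is flat with special fiber $\sB_0$. So $\sL$ has a subsheaf such that both the subsheaf and the quotient have $d$-dimensional support. This is impossible for a sheaf of rank one on a connected smooth space of dimension $d$.
\end{proof}

\begin{proposition}\label{prop:bounded}
There are an integral pair $(T,a)$, with $T$ a quasi-smooth $K$-affinoid, and an $a$-twisted line bundle on $X^\an_T$ with Hilbert polynomial $P$, with the following property. Every twisted line bundle over a finite extension of $K$, with integral twist and Hilbert polynomial $P$, becomes one of its fibers after a finite extension.
\end{proposition}
\begin{proof}
Let $S_m=\Spec (R^\circ/p^m)[a_1,\dots,a_b]$. Let $\sM_m$ be the stack over $S_m$ of flat families of finitely presented $\beta(a)$-twisted sheaves on $\fX\times S_m$. Modulo $p^m$ the cocycle $\beta(a)$ takes values in $\mu_{p^m}$, so these are the sheaves of weight one on a $\mu_{p^m}$-gerbe. The stack of coherent sheaves on a proper, finitely presented algebraic stack is algebraic and locally of finite presentation (\cite[Thm.~2.1.1]{Lie}, \cite{Hal}). Hence so is $\sM_m$.

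The stack $\sM_1$ parametrizes ordinary sheaves. Pure slope semistable sheaves on $\IP^n_{\bar k}$ with polynomial $P$ form a bounded family \cite[Thm.~4.4]{Lan}. So there is a smooth morphism $Q_1\to\sM_1$ from an affine scheme whose image contains all such sheaves. A smooth morphism from an affine scheme lifts along any first order thickening of algebraic stacks \cite[Tag 0CKI]{Stacks}. We obtain compatible smooth morphisms $Q_m\to\sM_m$. Their limit is an affine formal scheme $\mathfrak Q$, topologically of finite type over $R^\circ\langle a\rangle$, with a flat family $\sF$ of twisted sheaves. By Lemma~\ref{lem:langton} and smoothness, each line bundle in the statement is, after a finite extension, the fiber of $\sF$ at a point of the generic fiber $Q$ of $\mathfrak Q$.

Resolve the singularities of $Q_{\mathrm{red}}$ \cite{Tem}. Let $T'$ be the disjoint union of the members of a finite affinoid cover of the resolution. The pullback of $\sF$ to $X^\an_{T'}$ is flat over $T'$, hence perfect. Its rank is a locally constant function on $T'$. Where the rank is one, $\det\sF$ is an $a$-twisted line bundle, and it agrees with $\sF$ on every fiber where $\sF$ is invertible. Let $T$ be the union of the components of $T'$ on which the rank is one and $\det\sF$ has polynomial $P$. By Lemma~\ref{lem:hilbert}, $\det\sF$ over $T$ has the required property.
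\end{proof}

\subsection{Charts}

\begin{lemma}\label{lem:spread}
Let $U\to S^\an$ be \'etale and let $u\in U$ lie over $\Sigma$. Let $\sL$ be an $a_0$-twisted line bundle over the completed residue field of $u$, with $|a_0|\le1$. Then over a neighborhood of $u$ there is an $a$-twisted line bundle, with $a(u)=a_0$, whose fiber at $u$ has the same de Rham class and Hilbert polynomial as $\sL$.
\end{lemma}
\begin{proof}
Represent $\sL$ by a cochain $g$ on rational covers of the $X_{i,u}$. Functions defined over neighborhoods of $u$ are dense among functions on the fiber. By compactness, a strict bound on the fiber persists over a neighborhood. So the cover extends over an affinoid neighborhood of $u$, and there is an approximate line bundle $g'$ on it with $g'_u=g\exp\epsilon$ and $\|\epsilon\|<r$.

Write $\log\delta g'=a\cdot e+\delta\eta$. Then $a(u)=a_0$, and $\kappa=\epsilon-\eta_u$ is a cocycle. As $R^1f_*\sO_X$ commutes with base change, $1$-cocycles on the fiber can be approximated by $1$-cocycles defined over neighborhoods. Adding one of these to $\eta$, we may assume $\|\kappa\|<r$. After shrinking the neighborhood, $\|\eta\|<r$.

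Now $g'\exp(-\eta)$ has coboundary $\beta(a)$, and its fiber at $u$ is $g\exp\kappa$. This has the same class as $g$. It has the same polynomial by Lemma~\ref{lem:hilbert}, applied to the family $g\exp(t\kappa)$ with $|t|\le1$.
\end{proof}

Let $\bH\to S^\an$ be the analytic total space of $\sH$. Let $\bH^+$ be the set of points over $\Sigma$ with $|o|\le1$. Define
\[
Z_P\subseteq\bH^+
\]
to be the image of the map $c_T\colon T\to\bH$ given by the class of the family in Proposition~\ref{prop:bounded}. It is compact, and it contains the class of every line bundle considered in that proposition.

A \emph{chart} at $h\in Z_P$ consists of a connected space $U$ \'etale over $S^\an$, a point $u\in U$, and a section $c_U\colon U\to\bH$, such that $c_U$ is locally the class of an approximate line bundle, $c_U(u)=h$, and $c_U(U)\cap\bH^+\subseteq Z_P$. A connected open neighborhood of $u$ in a chart is again a chart. Lemma~\ref{lem:flat} and the openness of \'etale maps give the following principle.
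\begin{quote}
$(\dagger)$ Let $c$ be a flat section of $\sH$ over a quasi-smooth $T_1\to S^\an$, and suppose $c(z)=c_U(u)$. Then $c=c_U$ on a component of $T_1\times_{S^\an}U$ containing a point over $(z,u)$. The image of this component is a neighborhood of $z$ in $T_1$.
\end{quote}

\begin{theorem}\label{thm:charts}
Every $h\in Z_P$ has a chart. For every chart at $h$, the set $c_U(U)\cap\bH^+$ is a neighborhood of $h$ in $Z_P$.
\end{theorem}
\begin{proof}
Let $y\in\Sigma$ be the image of $h$, and $F$ its completed residue field. Since $c_T$ is flat, its coordinates have zero differential on the $F$-affinoid $T_y$. As $F$ has characteristic $0$, $c_T$ is constant on each irreducible component of $T_y$. So $h=c_T(z)$ for a point $z$ whose completed residue field is finite over $F$.

By \cite[Thm.~3.4.1]{Ber}, this field is the completed residue field of a point $u$ over $y$ in a space $U$ \'etale over $S^\an$. Apply Lemma~\ref{lem:spread} to the fiber of the family at $z$. After shrinking $U$ we get a twisted line bundle whose class satisfies $c_U(u)=h$. Its twist is integral on the analytic domain $c_U^{-1}(\bH^+)$. After shrinking again, its polynomial there is $P$, by Lemma~\ref{lem:hilbert}. So the rigid points of this domain map into $Z_P$. They are dense and $Z_P$ is closed, so $U$ is a chart.

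For any chart at $h$, $(\dagger)$ shows that an open neighborhood $O$ of $c_T^{-1}(h)$ in $T$ maps into $c_U(U)$. The set $c_T(T\smallsetminus O)$ is compact and does not contain $h$. This proves the second assertion.
\end{proof}

In the next statement $S$ is again an arbitrary smooth $K$-variety.

\begin{corollary}\label{cor:continuation}
Let $U$ be a connected smooth $K$-analytic space over $S^\an$, and $c$ a flat section of $\sH$ over $U$. If $c(u)\in N(X_u)$ for one rigid point $u$, then this holds for every rigid point. The classes $c(u)_\ell$ are then the values of a section of $R^2f_*\Q_\ell(1)$ over $U$.
\end{corollary}
\begin{proof}
Cover $U$ by the interiors of connected affinoid domains $U_1$, each mapping into some $\Sigma$ as in Set-up~\ref{setup:twist}. Since $U$ is connected, it suffices to prove the claims for one such $U_1$ containing $u$.

By Lemma~\ref{lem:standard} we can choose $m$ and $P$ with $mc(U_1)\subseteq\bH^+$ and $mc(u)\in Z_P$. The preimage of $Z_P$ under $mc$ is closed in $U_1$. It is open by Theorem~\ref{thm:charts} and $(\dagger)$, so it is all of $U_1$. By $(\dagger)$ again, $mc$ is \'etale locally the class of an approximate line bundle. The $\ell$-adic classes of these local bundles agree at rigid points by Lemma~\ref{lem:standard}(c), so they glue.
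\end{proof}

\section{Kuga--Satake abelian varieties}

\subsection{The basic set-up}

\begin{setup}\label{setup:KS}
We use the standard constructions in \cite[\S3]{MP16}. Let $(W,q)$ be a rational quadratic space of signature $(m,2)$ with $m\ge1$, and put $G=\mathrm{GSpin}(W)$. Let $\sfK=\sfK_\ell\sfK^\ell$ be a sufficiently small level, and $\Sh$ the base change to $K$ of the canonical model of the Shimura variety. It has a finite morphism to a moduli space $\mathcal A_{g,n_0}$ of principally polarized abelian varieties, with level $n_0\ge3$ prime to $p$. Let $A$ be the resulting abelian scheme, and put $B=A\times_\Sh A$.

The representation $W$ of $G$ defines a sub-VHS $\IW$ of K3 type in the second cohomology of $B$, twisted by $\Q(1)$. Let $\IW_\dR$ and $\IW_\ell$ be its realizations over $\Sh$. A $\sfK_\ell$-stable lattice $\Lambda\subseteq W\otimes\Q_\ell$ defines a lattice $\Lambda_y$ in each fiber $\IW_{\ell,y}$.

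A class $c\in N(B_y)$ is \emph{special} if $c\in\IW_{\dR,y}$ and $c_\ell\in\IW_{\ell,y}$. Let $L_\ell(y)\subseteq\IW_{\ell,y}$ be the $\Q_\ell$-span of the classes $c_\ell$ with $c$ special. Hodge classes of $\IW_y$ are divisor classes on $B_y$, so they are special. Put
\[
\Delta(y)=|\operatorname{disc}(\Lambda_y\cap L_\ell(y),q)|_\ell .
\]
\end{setup}

\begin{lemma}\label{lem:disc}
The number $\Delta(y)$ is non-zero. It is constant on the $K$-points of any connected open $U\subseteq\Sh^\an$ over which the connection $\IW_\dR$ is trivial.
\end{lemma}
\begin{proof}
Let $h$ be the product polarization on $B_y$, and $d=\dim B_y$. The representation $W$ of $\mathrm{Spin}(W)$ is non-trivial and absolutely irreducible. So $\IW_y$ is primitive, and on it the form $vv'h^{d-2}$ is a multiple of $q$. Choose a basis of $L_\ell(y)$ consisting of $\ell$-adic classes of special classes. By Lemma~\ref{lem:hodgeindex} its Gram matrix is invertible. Hence $\Delta(y)\ne0$.

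If $U$ has a $K$-point, it stays connected when we enlarge $K$. A special class at one point extends to a flat section of $\IW_\dR$ over $U$. By Corollary~\ref{cor:continuation}, this section is special at all rigid points and its $\ell$-adic classes form a section of $\IW_\ell$. So parallel transport in $U$ preserves $q$, $\Lambda$ and $L_\ell$.
\end{proof}

\subsection{Tate's theorem for special classes}

\begin{theorem}\label{thm:KS}
Let $y\in\Sh(K)$, and suppose that $\IW_y$ contains five independent Hodge classes. Assume that $k$ is finite or that $A_y$ has potentially good reduction. Then every Tate class in $\IW_{\ell,y}$ lies in $L_\ell(y)$.
\end{theorem}
\begin{proof}
\textbf{Step 1: Hecke translates.} A non-degenerate quadratic space of dimension five over $\Q_\ell$ is isotropic. So the $\Q_\ell$-span of the Hodge classes contains a hyperbolic pair $u,u^*$. Write $L_\ell(y)=\langle u,u^*\rangle\perp L'$. Suppose that the theorem fails. Then there is a Tate class $w\notin L'$ orthogonal to $u$ and $u^*$. Enlarge $K$ so that $u$ and $w$ are Galois invariant and, if $k$ is infinite, so that $A_y$ has good reduction.

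Lift $y$ to a point $\tilde y$ of infinite level at $\ell$. This identifies $\IW_{\ell,y}$ with $W\otimes\Q_\ell$, and gives a homomorphism $\varrho\colon\Gal(\bar K/K)\to\sfK_\ell$ describing the Galois action on $\tilde y$. For $t\in\Q_\ell$, the element $g_t=1+t\,uw$ of the Clifford algebra lies in $\mathrm{Spin}(W)(\Q_\ell)$. It commutes with $\varrho$. So $\tilde yg_t$ defines a point $y_t\in\Sh(K)$. The variety $A_{y_t}$ is related to $A_y$ by an $\ell$-power isogeny over $K$, and the two $\ell$-adic Tate modules are isomorphic Galois modules.

The natural quasi-isogeny respects $\IW$, $q$ and the spaces $N$. Therefore
\[
\Delta(y_t)=|\operatorname{disc}(\Lambda\cap g_t^{-1}L_\ell(y))|_\ell,\qquad
g_t^{-1}L_\ell(y)=\langle u,\ u^*+tw\rangle\oplus L'.
\]
As $|t|_\ell\to\infty$, these subspaces converge in the Grassmannian to $\langle u,w\rangle\oplus L'$, which has $u$ in its radical. So $\Delta(y_t)\to0$.

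Let $t$ run through the negative powers of $\ell$. By Lemma~\ref{lem:disc}, we get a contradiction once $y_t$ lies, for infinitely many $t$, in one connected open set on which $\IW_\dR$ is trivial.

\textbf{Step 2: $k$ is finite.} The $A_{y_t}$ are semistable because of the level structure. The geometric component groups of their N\'eron models all have the same order. Indeed, the $\ell$-part is determined by the Tate module, and the other parts are unchanged by $\ell$-power isogenies. This order is the discriminant of the monodromy pairing \cite[IX, \S11]{SGA7}.

Up to equivalence there are finitely many positive definite integral forms of rank at most $g$ with given discriminant. In a smooth toroidal compactification $\overline{\mathcal A}_{g,n_0}$, the monodromy pairing determines the intersection number of an $\sO_K$-point with the boundary \cite[IV, \S\S5--6]{FC}. So these intersection numbers are bounded. Since $\overline{\mathcal A}_{g,n_0}(\sO_K)$ is compact, the $A_{y_t}$ lie in a compact subset of $\mathcal A_{g,n_0}(K)$. Hence the $y_t$ have an accumulation point in $\Sh(K)$. The connection is trivial on a small polydisc around it.

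\textbf{Step 3: $k$ is infinite.} Up to isomorphism, only finitely many abelian varieties over $k$ are related to a given one by an isogeny of degree prime to $p$ (Zarhin and Mori; see \cite[Thm.~2.1]{Zar}). Each has finitely many principal polarizations up to automorphism. So the reductions of the $A_{y_t}$ give finitely many points of $\mathcal A_{g,n_0}(k)$. Thus, for infinitely many $t$, the $y_t$ lie over a single residue polydisc.

The Gauss--Manin connection of the universal abelian scheme is convergent \cite{Ogu}, so it is trivial on this polydisc. Hence $\IW_\dR$ is trivial on the preimage of the polydisc in $\Sh^\an$. That preimage is the tube of a finite set in the normalization of $\mathcal A_{g,n_0,\sO_K}$ in $\Sh$. It has finitely many connected components by \cite[Lem.~7.3.5]{dJ95}, and one of them contains $y_t$ for infinitely many $t$.
\end{proof}

\section{Proof of Theorem B}

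\subsection{Noether--Lefschetz points}

\begin{setup}\label{setup:curve}
In Theorem B, suppose first that $V$ is of K3 type with non-constant period map. Replace $S$ by a smooth connected curve $C\to S$ through $x$ on which the period map is non-constant. Polarize $V$ and add a constant summand $\Q^5$ of type $(0,0)$. After passing to a finite \'etale cover of $C$, we get a period morphism $C_\IC\to\Sh_\IC$ as in Set-up~\ref{setup:KS}. It is algebraic by Borel's theorem.

We keep the letters $A,B,\IW$ for the pullbacks to $C$, so that $\IW=V\perp\Q^5$. Let
\[
\pi\colon\IW\to V\subseteq R^2f_{\IC*}\Q(1)
\]
be the projection. Its de Rham realization $\pi_\dR$ is algebraic, because both connections are regular. Enlarge $K$ so that $C$, $x$, the period morphism and $\pi_\dR$ are defined over $K$.
\end{setup}

\begin{lemma}\label{lem:NL}
\begin{enumerate}[\upshape(a)]
\item There are finitely many points $x_j\in C(\bar K)$ and Hodge classes $\xi_j\in\IW_{x_j}$ whose parallel transports span $\IW$, and none of which stays Hodge in a neighborhood of $x_j$.
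\item After enlarging $K$, the $\ell$-adic realization $\pi_\ell$ is a morphism of local systems on $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) This is Green's argument; see \cite[\S5.3.4]{Voi}. Trivialize $\IW$ over a complex disc, and let $\omega(t)$ span $\IW^{1,-1}_t$. There is a real vector $\lambda$ orthogonal to $\omega(0)$ such that $(\lambda,\omega(t))$ is not identically zero. Otherwise the isotropic line through $\omega(t)$ would stay in the plane $\langle\omega(0),\overline{\omega(0)}\rangle$, and would be constant. By Hurwitz's theorem, $(\xi,\omega(t))$ has an isolated zero for every rational $\xi$ near $\lambda$. These $\xi$ span $W$.

(b) The graph of $\pi_\ell$ is the geometric local system generated by the vectors $(\xi_j,\pi\xi_j)$. These are pairs of divisor classes on $B_{x_j}$ and $X_{x_j}$. Enlarge $K$ so that the points and the divisor classes are rational. The arithmetic fundamental group is the semidirect product of the geometric one and the Galois group at $x_j$. It therefore preserves the span of the geometric orbit of each $(\xi_j,\pi\xi_j)$, and hence the graph.
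\end{proof}

\subsection{A minimum principle}

Call a special class $c$ at a point $x'\in C(\bar K)$ \emph{matched} if $\pi_\dR(c)$ lies in $N(X_{x'})$ and has $\ell$-adic class $\pi_\ell(c_\ell)$. The matched classes form a $\Q$-vector space.

\begin{proposition}\label{prop:matched}
Every special class at $x$ is matched.
\end{proposition}
\begin{proof}
\textbf{Step 1: zeros.} Let $c$ be a flat section of $\IW_\dR$ over a connected space $U$ \'etale over $C^\an$. Apply Corollary~\ref{cor:continuation} to $B$ and to $X$, and use Lemma~\ref{lem:NL}(b). We see that if $c$ is special, or matched, at one rigid point, then it is so at all rigid points. We then call the section $c$ special, or matched.

If $c$ is special and $o(c)$ has a zero, then $c$ is matched. Indeed, $o(c)$ then vanishes at a rigid point. There $c$ is a divisor class by Lemma~\ref{lem:standard}(b), hence a Hodge class of $\IW$. Its image under $\pi$ is a divisor class by the Lefschetz $(1,1)$-theorem.

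\textbf{Step 2: a disc of matched classes.} Let $D$ be an open disc around $x_1$ on which $\IW_\dR$ is trivial. Extend $\xi_1$ to a flat section over $D$. It is matched by Step 1. The section $o(\xi_1)$ has an isolated zero at $x_1$, since its Taylor series is the same over $\bar K$ as over $\IC$.

Let $c$ be a special class at any rigid point of $D$. Extend it to a flat section over $D$, after a finite extension of the ground field. For large $m$, the section $o(\xi_1+p^mc)$ still has a zero in $D$. So $\xi_1+p^mc$ is matched, and hence so is $c$. In particular, we may assume $x\notin D$.

\textbf{Step 3: the punctures.} Shrink $C$, keeping $x$ and $x_1$, and shrink $D$ accordingly. We may thus assume that $C$ is affine, that $B\subseteq\IP^n_C$, and that the second cohomology sheaf of $\sO_B$ has a basis whose first element spans the line bundle $o(\IW_\dR)$. So $o$ is a single function on the total space $\mathbf W$ of $\IW_\dR$.

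Let $\bar C$ be the smooth compactification, and enlarge $K$ so that the punctures are rational. Let $D_0$ be an open disc around $x_1$, strictly smaller than $D$. Let $D_1,\dots,D_\nu$ be small open discs around the punctures. We take all these discs with disjoint closures, and not containing $x$. Let $\eta_i$ be the boundary point of $D_i$, and $t_i$ a coordinate on $D_i$. Put
\[
\Sigma=\bar C^\an\smallsetminus(D_0\cup\dots\cup D_\nu).
\]
This is a connected affinoid in $C^\an$ containing $x$ and the $\eta_i$. We apply Set-up~\ref{setup:twist} to $B$ and $\Sigma$.

Fix $i\ge1$. Consider a curve $U$ \'etale over $C^\an$, and a branch of $U$ lying over the branch at $\eta_i$ which points into $D_i$. Along it, a non-zero function has absolute value $\gamma|t_i|^\alpha$ for constants $\gamma>0$ and $\alpha\in\Q$. Call $\alpha$ the \emph{order} of the function.

We claim that the non-zero functions $o(c)$, for flat sections $c$ of $\IW_\dR$, have at most $\dim W$ different orders as $U$ and the branch vary. Indeed, finitely many such sections can be pulled back to one connected curve, with one branch lying over all the given ones. Functions of distinct orders along this branch are linearly independent over the constants. But the flat sections on a connected curve have dimension at most $\dim W$ over the constants.

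By Riemann--Roch there is a rational function $s$ on $\bar C$ which is regular outside $x_1$, is non-zero at $x$, and vanishes at each puncture to an order larger than all the orders just considered. Then:
\begin{quote}
$(*)$ for $i\ge1$, every non-zero $|o(c)/s|$ is strictly increasing along every branch which enters $D_i$ from $\eta_i$.
\end{quote}

\textbf{Step 4: the minimum.} Let $c$ be a special class at $x$, defined over $K$ after enlarging. Choose $\varepsilon>|o(c)/s(x)|$. Replace $(c,\varepsilon)$ by $(mc,|m|\varepsilon)$ for a sufficiently divisible $m$. We may then assume that $\varepsilon|s|\le1$ on $\Sigma$ and that $c\in Z_P$ for some $P$. Let $Z$ be the connected component containing $c$ of the compact set
\[
\{h\in Z_P\cap\mathbf W:\ |o(h)|\le\varepsilon|s|\}.
\]
Let $(U,u)$ be a chart at a point $h\in Z$. By Lemma~\ref{lem:flat}, $c_U$ is a section of $\IW_\dR$. Let $U^+\subseteq U$ be the analytic domain of points over $\Sigma$ where $|o(c_U)|\le\varepsilon|s|$. It is locally connected. So by Theorem~\ref{thm:charts}, for small $U$ the set $c_U(U^+)$ is contained in $Z$ and is a neighborhood of $h$ in $Z$.

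By Step 1 and $(\dagger)$, whether $c_U$ is special, or matched, is independent of the chart and locally constant on $Z$. Hence all these charts are special. Suppose that $c$ is not matched. Then none of them is matched. By Steps 1 and 2, $o$ has no zero on $Z$, and no point of $Z$ lies over $\eta_0$. Put $\phi=o/s$. Then $|\phi|\colon Z\to(0,\varepsilon]$ is continuous.

Suppose that $|\phi|$ is constant on $Z$. Its value is less than $\varepsilon$, so for small charts $U^+$ is the whole preimage of $\Sigma$. Thus the image of $Z$ in $\Sigma$ is open. It is also compact, so it is all of $\Sigma$. But it does not contain $\eta_0$.

So $|\phi|$ is not constant. As $Z$ is compact and connected, $|\phi|$ attains its minimum at a point $h$ near which it is not constant. Take a small chart $(U,u)$ at $h$. The function $\phi$ is invertible near $u$, so $\log|\phi|$ is harmonic there \cite{Thu}. Not being constant near $u$, it decreases strictly along some branch at $u$. By minimality this branch does not lie in $U^+$, so it does not lie over $\Sigma$. It therefore enters some $D_i$ from $\eta_i$, and $i\ne0$. This contradicts $(*)$.
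\end{proof}

\subsection{Proof of Theorem B}

By Lemma~\ref{lem:model}, Theorem B follows from the next statement.

\begin{theorem}\label{thm:main}
Under the hypotheses of Theorem B, the subspace $V_x\otimes\Q_\ell$ is stable under an open subgroup of $\Gal(\bar K/K)$, and its Tate classes lie in $N_\ell(X_x)$.
\end{theorem}
\begin{proof}
If both claims hold for the irreducible summands of $V$, they hold for $V$. A summand of type $(0,0)$ is spanned by divisor classes. So we may work in Set-up~\ref{setup:curve}.

The summand $\Q^5$ is spanned by divisor classes. Hence, after enlarging $K$, the decomposition $\IW_{\ell,x}=(V_x\otimes\Q_\ell)\perp\Q_\ell^5$ is Galois stable. By Lemma~\ref{lem:NL}(b), $\pi_\ell$ embeds the first summand equivariantly in $H^2(X_{x,\bar K},\Q_\ell(1))$. This gives the first claim.

If $k$ is infinite, an open subgroup of inertia acts trivially on $\IW_{\ell,x}$. The kernel of $G\to\mathrm{SO}(W)$ consists of scalars, and inertia acts quasi-unipotently on the Tate module of $A_x$. So it acts on the Tate module through a finite group, and $A_x$ has potentially good reduction. Thus Theorem~\ref{thm:KS} applies for every $k$. It shows that the Tate classes in $\IW_{\ell,x}$ are spanned by special classes. By Proposition~\ref{prop:matched}, $\pi_\ell$ maps them into $N_\ell(X_x)$.
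\end{proof}

\begin{remark}\label{rmk:constant}
Suppose instead that $R^2f_{\IC*}\Q$ has constant period map, so that its monodromy is finite. After passing to a finite \'etale cover and enlarging $K$, the connection $\sH$ is trivial and $R^2f_*\Q_\ell(1)$ is geometrically constant. The resulting identification of fibers preserves Tate classes. By Corollary~\ref{cor:continuation} it also preserves $N_\ell$. So if all Tate classes lie in $N_\ell$ for one fiber, the same holds for every fiber.
\end{remark}

We record the way in which Theorem~\ref{thm:main} produces cycles.

\begin{lemma}\label{lem:cycles}
Let $\sX$ be a projective $\sO_K$-scheme, $Y$ a smooth projective geometrically connected $K$-variety of dimension $e$, and $\psi\colon Y\to\sX_K$ a morphism. For each $v\in N_\ell(Y)$ there is an $(e-1)$-cycle $z$ on $\sX_{\bar k}$, with $\Q_\ell$-coefficients, such that
\[
\int_{[Y_{\bar K}]}v\cup\psi^*\spe(b)=\int_z b\qquad\text{for all } b\in H^{2e-2}(\sX_{\bar k},\Q_\ell(e-1)).
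\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:model} and linearity, we may assume that $v=\spe\,c_1(L)$ for a model $\sY$ to which $\psi$ extends. Take $z=\psi_*(c_1(L)\cap[\sY_{\bar k}])$, and use \eqref{eq:trace} and the projection formula.
\end{proof}

\section{Surfaces with $p_g=1$}

\subsection{Components of degenerations}

The following proposition contains Theorem A(a).

\begin{proposition}\label{prop:components}
The conclusion of Theorem A holds whenever $X$ is a fiber of a smooth projective family $f$ over $\bar K$ for which $R^2f_*\Q(1)$ is a $\heartsuit$-variation.
\end{proposition}
\begin{proof}
Enlarge $K$ so that everything is defined over it. Blow up points of $X$ to get a surface $X'$ with a birational morphism $\psi\colon X'\to\sX_K$. By Theorem~\ref{thm:main} and the blow-up formula, all Tate classes in $H^2(X'_{\bar K},\Q_\ell(1))$ lie in $N_\ell(X')$.

Let $Y$ be a resolution of a reduced component of $\sX_{\bar k}$, and let $m$ be the multiplicity of that component. Let $T\subseteq H^2(Y,\Q_\ell(1))$ be the orthogonal complement of the divisor classes. It is non-degenerate, and complementary to their span. The Tate conjecture for surfaces is birationally invariant and descends along finite extensions. So it suffices to show that every Tate class $\alpha\in T$ is zero.

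Choose a dense open $Y^\circ\subseteq Y$ which maps isomorphically to an open subset of $(\sX_{\bar k})_{\mathrm{red}}$. Every $\beta\in T$ vanishes on $Y\smallsetminus Y^\circ$, so it lifts to $H^2_c(Y^\circ,\Q_\ell(1))$. Extend a lift by zero to a class $\tilde\beta\in H^2(\sX_{\bar k},\Q_\ell(1))$. Then $\tilde\beta$ has degree zero on every integral curve in $\sX_{\bar k}$. This is clear if the curve misses $Y^\circ$. Otherwise the degree is that of $\beta$ on the strict transform.

The kernel of $H^2_c(Y^\circ,\Q_\ell(1))\to H^2(Y,\Q_\ell(1))$ is a quotient of $H^1(Y\smallsetminus Y^\circ,\Q_\ell(1))$, so it has negative weights. We may therefore choose $\tilde\alpha$ to be a Tate class. Then $v=\psi^*\spe(\tilde\alpha)$ is a Tate class, so $v\in N_\ell(X')$. Let $z$ be the $1$-cycle given by Lemma~\ref{lem:cycles}. By \eqref{eq:trace}, for all $\beta\in T$,
\[
m\,(\alpha\cdot\beta)=\int_{[\sX_{\bar k}]}\tilde\alpha\cup\tilde\beta=\int_{[X'_{\bar K}]}v\cup\psi^*\spe(\tilde\beta)=\int_z\tilde\beta=0 .
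\]
Hence $\alpha=0$.
\end{proof}

\subsection{Fibers of the period map}

\begin{proposition}\label{prop:fibers}
Let $(X_t)_{t\in M}$ be a family of minimal surfaces of general type with $p_g=1$ over a connected complex manifold. Suppose that the Kodaira--Spencer map is injective and the period map of $H^2$ is constant. Then $\dim M\le K_{X_t}^2+1-q(X_t)$.
\end{proposition}
\begin{proof}
Work near a general point of $M$. Choose non-zero holomorphic $2$-forms $\sigma_t$ whose cohomology classes form a flat section. Blow up points on the canonical curves, in the family, until the zero locus of $\sigma_t$ is a relative simple normal crossing divisor. Let $X$ be the surface at the chosen point and $D$ its canonical curve. Let $\tilde X$ be the blow-up and $H$ the pullback of $D$. The divisor $H$ is nef with $H^2>0$. Its support $E$ is connected, and is the zero set of $\sigma$ on $\tilde X$. Below, $\Gamma$ runs through the components of $E$.

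\textbf{Step 1: a linear map.} We can cover the family by coordinate polydiscs in which $\sigma_t=x^ay^b\,dx\wedge dy$ with $a,b\ge0$. Indeed, a unit factor $u$ is absorbed by replacing $x$ with $\big((a+1)\int_0^xu\,x^a dx\big)^{1/(a+1)}$. Each polydisc lifts a tangent vector $\theta$ of $M$ to a vector field. The differences $v_{ij}$ of these lifts form a Kodaira--Spencer cocycle, and they preserve $\sigma$. So the $1$-forms $v_{ij}\lrcorner\sigma$ are closed.

Up to sign, the image of this cocycle of $1$-forms in $H^2(\tilde X,\IC)$ is $\nabla_\theta[\sigma]=0$. The map $H^1(\tilde X,\Omega^1_{\mathrm{closed}})\to H^2(\tilde X,\IC)$ is injective by Hodge theory. Hence
\[
v_{ij}\lrcorner\sigma=w_j-w_i
\]
for closed $1$-forms $w_i$, unique up to $H^0(X,\Omega^1)$. As $\sigma$ vanishes along $E$, the $w_i$ define a global $1$-form on each $\Gamma$. This gives a linear map
\[
T_tM\longrightarrow \Big(\bigoplus_\Gamma H^0(\Gamma,\Omega^1_\Gamma)\Big)\Big/H^0(X,\Omega^1_X).
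\]
We have $h^0(\sO_D)=1$ because $H^1(-K_X)=0$. So $\sum g(\Gamma)\le h^1(\sO_D)=K_X^2+1$. Also $q\le1$ because $\chi(\sO_X)\ge1$. If $q=1$, then $E$ is not contained in a fiber of the Albanese map, since $H^2>0$. Thus $H^0(X,\Omega^1_X)$ injects into the direct sum, and the target has dimension at most $K_X^2+1-q$.

\textbf{Step 2: injectivity.} Suppose that $\theta$ maps to zero. Then we may take $w_i=dh_i$ with $h_i$ vanishing on $E$. We now use the method of Ramanujam's connectedness lemma \cite{Ram}.

Let $a_\Gamma$ be the order of $\sigma$ along $\Gamma$, and $m_\Gamma$ the multiplicity of $\Gamma$ in $H$. Then $a_\Gamma\ge m_\Gamma\ge1$, and $a_\Gamma=m_\Gamma$ if $\Gamma$ is not exceptional. The function $h_j-h_i$ vanishes on $\Gamma$, and its differential vanishes there to order at least $a_\Gamma$. So it vanishes to order at least $a_\Gamma+1$. Hence
\[
n_\Gamma=\min(\operatorname{ord}_\Gamma h_i,\ a_\Gamma+1)\ge1
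\]
is independent of the polydisc meeting $\Gamma$. Put $R=\sum n_\Gamma\Gamma$. If $n_\Gamma\le a_\Gamma$, the $h_i$ define a non-zero section of $\sO_\Gamma(-R)$, so $R\cdot\Gamma\le0$.

Let $\lambda=\min n_\Gamma/m_\Gamma$, and suppose $\lambda\le1$. If $\Gamma$ attains the minimum, then $n_\Gamma\le a_\Gamma$, so
\[
0\ge R\cdot\Gamma=\lambda\,H\cdot\Gamma+(R-\lambda H)\cdot\Gamma .
\]
Both terms on the right are non-negative. So $H\cdot\Gamma=0$, and every component meeting $\Gamma$ also attains the minimum. As $E$ is connected, this gives $H^2=0$, which is false.

Thus $\lambda>1$, and $n_\Gamma=a_\Gamma+1$ for each non-exceptional $\Gamma$. The vector fields $u_i$ defined by $u_i\lrcorner\sigma=dh_i$ are therefore holomorphic away from the exceptional curves, and $v_{ij}=u_j-u_i$. So the Kodaira--Spencer class of $\theta$ in $H^1(X,T_X)$ vanishes outside a finite subset of $X$. It vanishes on $X$ by Hartogs' theorem. Hence $\theta=0$.
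\end{proof}

\subsection{Proof of Theorem A}

It remains to treat case (b). We exhibit the given component in a degeneration to which case (a) applies.

\begin{proof}
\textbf{Step 1: a family.} View $X$ as a complex surface, and write $\chi=2-q$. Every component of its Kuranishi space has dimension at least $10\chi-2K_X^2$. The Kodaira--Spencer map is injective near the origin, since $H^0(T_X)=0$. The inequality $K_X^2\le3\chi$ gives
\[
10\chi-2K_X^2>K_X^2+\chi-1=K_X^2+1-q .
\]
By Proposition~\ref{prop:fibers}, the period map is non-constant on every component.

Map one component to a Hilbert scheme by taking $5$-canonical models, and take the Zariski closure of the image. This is an irreducible variety containing the point of the canonical model $X^{\mathrm{can}}$. Over a dense open subset, the minimal resolutions form a $\heartsuit$-family. Choose an irreducible curve through the point of $X^{\mathrm{can}}$ and through two points of this open subset with non-isomorphic Hodge structures, and normalize it.

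After enlarging $K$, we obtain a flat projective family $(F_t)$ over a smooth $K$-curve $C$, and a point $t_0\in C(K)$ with $F_{t_0}=X^{\mathrm{can}}$. For all but finitely many $t$, the surface $F_t$ is geometrically integral and birational to a member of a $\heartsuit$-family.

\textbf{Step 2: moving the degeneration.} We may assume that the given component $Y$ of $\sX_{\bar k}$, and the birational map to $X$, are defined over $k$ and $K$. Let $\xi$ be the generic point of $Y$. Then $\sO_{\sX,\xi}[1/p]=K(X)$. Choose $u_1,\dots,u_m\in\sO_{\sX,\xi}$ whose residues generate $k(Y)$.

For $n\gg0$ write $u_j=s_j/s_0$ with $s_j\in H^0(X^{\mathrm{can}},\sO(n))$. Append to the list $s_0,\dots,s_m$ a basis of this space, multiplied by a power of $p$ so that all the ratios $s_j/s_0$ lie in $\sO_{\sX,\xi}$. The list embeds $X^{\mathrm{can}}$ in a projective space $\IP_K$. The scheme $\Spec\sO_{\sX,\xi}$ maps to the closure of $X^{\mathrm{can}}$ in $\IP_{\sO_K}$, and the image of $\xi$ has residue field $k(Y)$. So the special fiber of this closure has a component birational to $Y$.

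The $s_j$ extend over a Zariski neighborhood of $t_0$, where they embed $F_t$ in $\IP_K$. The Hilbert scheme of $\IP_{\sO_K}$ with given polynomial is projective, so its reduction map on $K$-points is locally constant. Hence, for $t\in C(K)$ close to $t_0$, the closure of $F_t$ has the same special fiber as the closure of $X^{\mathrm{can}}$. Choose such a $t$ outside the finite set of Step 1, and apply Proposition~\ref{prop:components} to the closure of $F_t$.
\end{proof}

\section{Cycles of higher codimension}

\begin{proof}[Proof of Theorem C]
Let $d$ be the relative dimension of $f$. By (ii) and \cite[Cor.~8.2.8]{Del}, there are smooth projective connected varieties $Y_j$ of dimension $d-i+1$ mapping to the geometric generic fiber, such that the Gysin images of the $H^2(Y_j)$ span $H^{2i}$. Spread them out to smooth projective families $f_j\colon Y_j\to S$ with morphisms $\psi_j\colon Y_j\to\sX_S$. Here $S$ is a smooth variety, \'etale and dominant over $\sfM_\Q$.

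Let $s\in\sfM$ have characteristic $p$. Blow up the closure of $s$, normalize, and complete at a generic point of the exceptional divisor lying over $s$. This gives a field $K$ as in Theorem B, and a morphism $\Spec\sO_K\to\sfM$ sending the closed point to $s$ and the generic point to the generic point. After enlarging $K$, the generic point lifts to a point $x\in S(K)$. Replace $S$ by the component of $S_K$ containing $x$.

The Gysin morphism
\[
\bigoplus_j R^2f_{j,\IC*}\Q(1)\longrightarrow R^{2i}f_{\IC*}\Q(i)
\]
is a surjection of polarizable VHS on $S_\IC$. Its target is a $\heartsuit$-variation by (i). By semisimplicity there are sub-VHS $V_j\subseteq R^2f_{j,\IC*}\Q(1)$ whose direct sum maps isomorphically to the target. Each $V_j$ is a $\heartsuit$-variation.

The proof of the first claim of Theorem~\ref{thm:main} does not use the hypothesis on inertia. So after enlarging $K$ we have an isomorphism of Galois modules
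\[
\bigoplus_j V_{j,x}\otimes\Q_\ell\xrightarrow{\ \sim\ }H^{2i}(\sX_{\bar K},\Q_\ell(i))\cong H^{2i}(\sX_{\bar k},\Q_\ell(i)).
\]
The right side is unramified, so Theorem~\ref{thm:main} applies to each $V_j$.

Let $\alpha$ be a Tate class of $\sX_s$ in degree $2i$. Then $\spe(\alpha)=\sum_j\psi_{j*}v_j$ with $v_j\in N_\ell(Y_{j,x})$. By Lemma~\ref{lem:cycles} there is a $(d-i)$-cycle $z$ on $\sX_{\bar k}$, with $\Q_\ell$-coefficients, such that $\int\alpha\cup b=\int_zb$ for all $b\in H^{2d-2i}(\sX_{\bar k},\Q_\ell(d-i))$. By Poincar\'e duality, $\alpha$ is the class of $z$.

The span of the cycle classes does not change under extension of algebraically closed fields. So $\alpha$ is algebraic over an algebraic closure of $k(s)$. If $\alpha$ is Galois invariant, averaging shows that it is algebraic over $k(s)$.
\end{proof}

\begin{thebibliography}{Stacks}
\small
\bibitem[Ber]{Ber} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
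\bibitem[BL]{BL} S. Bosch and W. L\"utkebohmert, \emph{Formal and rigid geometry I, II}, Math. Ann. 295 and 296 (1993).
\bibitem[BO]{BO} P. Berthelot and A. Ogus, \emph{F-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).
\bibitem[BS]{BS} S. Bloch and V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
\bibitem[Cha13]{Cha13} F. Charles, \emph{The Tate conjecture for K3 surfaces over finite fields}, Invent. Math. 194 (2013).
\bibitem[Cha16]{Cha16} F. Charles, \emph{Birational boundedness for holomorphic symplectic varieties, Zarhin's trick for K3 surfaces, and the Tate conjecture}, Ann. of Math. 184 (2016).
\bibitem[Del]{Del} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).
\bibitem[DIM]{DIM} O. Debarre, A. Iliev and L. Manivel, \emph{Special prime Fano fourfolds of degree 10 and index 2}, in Recent Advances in Algebraic Geometry, Cambridge Univ. Press, 2015.
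\bibitem[dJ95]{dJ95} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).
\bibitem[dJ96]{dJ96} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of Abelian Varieties}, Springer, 1990.
\bibitem[FM]{FM} L. Fu and B. Moonen, \emph{The Tate conjecture for even dimensional Gushel--Mukai varieties in characteristic $p\ge5$}, preprint (2022).
\bibitem[GY]{GY} H. Guo and Z. Yang, \emph{The Tate conjecture for surfaces of geometric genus one---embracing singularities}, arXiv:2501.18541.
\bibitem[Hal]{Hal} J. Hall, \emph{Openness of versality via coherent functors}, J. Reine Angew. Math. 722 (2017).
\bibitem[Heu]{Heu} B. Heuer, \emph{Line bundles on perfectoid covers: case of good reduction}, arXiv:2105.05230.
\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The Geometry of Moduli Spaces of Sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
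\bibitem[HYZ]{HYZ} P. Hamacher, Z. Yang and X. Zhao, \emph{On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics}, arXiv:2207.11904.
\bibitem[Lan]{Lan} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).
\bibitem[Li]{Li} S. Li, \emph{On rigid varieties with projective reduction}, arXiv:1704.03109.
\bibitem[Lie]{Lie} M. Lieblich, \emph{Remarks on the stack of coherent algebras}, Int. Math. Res. Not. (2006).
\bibitem[LMS]{LMS} M. Lieblich, D. Maulik and A. Snowden, \emph{Finiteness of K3 surfaces and the Tate conjecture}, Ann. Sci. \'ENS 47 (2014).
\bibitem[LP]{LP} C. Lazda and A. P\'al, \emph{Cycle classes in overconvergent rigid cohomology and a semistable Lefschetz $(1,1)$ theorem}, arXiv:1701.05017.
\bibitem[Moo]{Moo} B. Moonen, \emph{On the Tate and Mumford--Tate conjectures in codimension 1 for varieties with $h^{2,0}=1$}, Duke Math. J. 166 (2017).
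\bibitem[Mor]{Mor} M. Morrow, \emph{A variational Tate conjecture in crystalline cohomology}, arXiv:1408.6783.
\bibitem[MP15]{MP15} K. Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015).
\bibitem[MP16]{MP16} K. Madapusi Pera, \emph{Integral canonical models for Spin Shimura varieties}, Compos. Math. 152 (2016).
\bibitem[Ogu]{Ogu} A. Ogus, \emph{F-isocrystals and de Rham cohomology II: convergent isocrystals}, Duke Math. J. 51 (1984).
\bibitem[Ram]{Ram} C. P. Ramanujam, \emph{Remarks on the Kodaira vanishing theorem}, J. Indian Math. Soc. 36 (1972).
\bibitem[SGA4]{SGA4} \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas, Tome 3}, Lecture Notes in Math. 305.
\bibitem[SGA7]{SGA7} \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288.
\bibitem[Stacks]{Stacks} \emph{The Stacks Project}, chapter ``More on Morphisms of Stacks'', section ``Lifting affines''.
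\bibitem[Tat]{Tat} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966).
\bibitem[Tem]{Tem} M. Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. 219 (2008).
\bibitem[Thu]{Thu} A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Rennes, 2005.
\bibitem[Voi]{Voi} C. Voisin, \emph{Hodge Theory and Complex Algebraic Geometry II}, Cambridge Univ. Press, 2003.
\bibitem[Zar]{Zar} Yu. G. Zarhin, \emph{Abelian varieties over fields of finite characteristic}, arXiv:1301.5594.
\end{thebibliography}

\end{document}
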